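\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\theoremstyle{plain}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}

\begin{document}

\title[Global testing functions and harmonic measure]{Global testing functions for the Cauchy integral and quantitative absolute continuity of harmonic measure}
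\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a compact Ahlfors regular set in the plane carries a para-accretive function with bounded Cauchy transform if and only if its harmonic measure is weak-$A_\infty$. Consequently, the system of local testing functions in Christ's $T(b)$ theorem cannot be replaced by one global function, or by finitely many.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The boundedness of a singular integral can often be read off from its action on very few functions. For an antisymmetric standard kernel, the $T(b)$ theorem of David--Journ\'e--Semmes \cite{DJS} needs only one:
\begin{equation}\label{eq:DJS}
 \|T\|_{L^2\to L^2}<\infty\ \Leftrightarrow\ Tb\in BMO\ \text{ for some para-accretive } b.
\end{equation}
In the classical applications, such as the Cauchy integral on a Lipschitz curve \cite{CJS} or its Clifford analogue on a hypersurface \cite{Semmes}, the geometry supplies a function $b$ for which $Tb$ is even bounded. Bounded transforms are also what matters for analytic capacity. Christ \cite{Christ} showed that one may always ask for them, at the price of using a different function on each cube:
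\begin{equation}\label{eq:Christ}
 \|T\|_{L^2\to L^2}<\infty\ \Leftrightarrow\ \forall Q\ \exists\, b_Q:\
 \begin{cases}|b_Q|\le C1_Q,\quad \|Tb_Q\|_\infty\le C,\\ |\int b_Q\,d\sigma|\ge c\,\sigma(Q).\end{cases}
\end{equation}
Nazarov--Treil--Volberg \cite{NTV} extended this to non-doubling measures.

These two criteria leave open whether their advantages can be combined: \emph{does a bounded $T$ admit a single para-accretive $b$ with $Tb\in L^\infty$?} Christ's proof does assemble the $b_Q$ into a global function, but controls its image only in $BMO$. We know of no answer in the literature, even for the Cauchy integral on a regular set, which is the operator that motivated \eqref{eq:Christ}. For this operator, the conditions \eqref{eq:DJS} and \eqref{eq:Christ} are equivalent to uniform rectifiability, by Mattila--Melnikov--Verdera \cite{MMV}.

In this paper, we answer the question in the negative, and we determine exactly which regular sets have such a function. The deciding property turns out to be the weak-$A_\infty$ condition for harmonic measure, a quantitative form of absolute continuity. It implies uniform rectifiability \cite{HLMN,MT}, and an example of Bishop--Jones \cite{BJ} shows that it is strictly stronger. See \cite{AHMMT} for its geometric meaning and its relation to the $L^p$ Dirichlet problem.

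Let us fix the setting. A compact set $E\subset\C$ of positive diameter is \emph{regular} if $\sigma:=\cH^1|_E$ satisfies
\[
 C_0^{-1}r\le\sigma(B(x,r))\le C_0r,\qquad x\in E,\quad 0<r\le\diam E.
\]
Let $\Omega:=\widehat\C\setminus E$, which need not be connected. For $b\in L^\infty(\sigma;\C^N)$, put
\[
 \cC b(z):=\int_E\frac{b(w)}{w-z}\,d\sigma(w),\qquad z\in\Omega.
\]
We say that $\cC b$ is bounded if it is bounded on $\Omega$. This is the same as a uniform $L^\infty(\sigma)$ bound for the truncated Cauchy integrals of $b$: the truncation at $x$ and radius $r$ differs from $\cC b(z)$ by $O(\|b\|_\infty)$ when $|z-x|\approx\dist(z,E)\approx r$.

The function $b$ is \emph{para-accretive} if, for some $\delta>0$, every dyadic cube $Q$ of $E$ contains a dyadic cube $Q'$ with
\[
 \Big|\int_{Q'}b\,d\sigma\Big|\ge\delta\sigma(Q).
\]
The harmonic measure $\omega^z$ of $\Omega$ is \emph{weak-$A_\infty$} if there are $C,\theta>0$ such that
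\begin{equation}\label{eq:weakA}
 \omega^z(Z)\le C\Big(\frac{\sigma(Z)}{r}\Big)^\theta\omega^z(2B)
\end{equation}
for all discs $B=B(x,r)$ with $x\in E$ and $r<\frac14\diam E$, all $z\in\Omega\setminus4B$, and all Borel sets $Z\subset E\cap B$.

\begin{theorem}\label{thm:main}
For a compact regular set $E\subset\C$, the following are equivalent:
\begin{enumerate}[\upshape(i)]
\item There is a para-accretive $b\in L^\infty(\sigma;\C)$ such that $\cC b$ is bounded.
\item For some $N$, there is a para-accretive $b\in L^\infty(\sigma;\C^N)$ such that $\cC b$ is bounded.
\item The harmonic measure of $\Omega$ is weak-$A_\infty$.
\end{enumerate}
\end{theorem}

Condition (ii) permits finitely many testing functions, and the one that is non-degenerate may change from cube to cube. The theorem shows that this freedom gains nothing, whereas the infinite systems in \eqref{eq:Christ} are strictly more general:

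\begin{corollary}\label{cor:example}
There is a compact regular set on which the Cauchy integral is bounded on $L^2(\sigma)$, while $\cC b$ is unbounded for every $N$ and every para-accretive $b\in L^\infty(\sigma;\C^N)$.
\end{corollary}

\begin{proof}[Proof assuming Theorem~\ref{thm:main}]
Take a uniformly rectifiable set whose harmonic measure charges a set of zero length. The first such example is due to Bishop--Jones \cite{BJ}, and we give a short construction in Proposition~\ref{prop:example}. The Cauchy integral is bounded by David's theorem \cite{David}, but (iii) fails.
\end{proof}

The link between the two sides of Theorem~\ref{thm:main} is that para-accretivity of $b$ forces $\cC b$ to oscillate in every disc centred on $E$, while a bounded harmonic function can oscillate only a limited amount along a Brownian path. Estimates for \emph{all} bounded solutions have been used to obtain the $A_\infty$ property in Lipschitz domains \cite{KKPT}. On the complement of a regular set, however, such estimates detect only uniform rectifiability \cite{GMT,HMM}. Here the additional information comes from a lower bound for \emph{one} function. In the opposite direction, we build this function by choosing a side of $E$ at random in each flat region, and then removing the randomness.

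Our results concern regular sets in the plane. The construction of $b$ uses zeros of holomorphic functions, and we make no claim about higher dimensions or non-doubling measures.

\subsection{Plan of the paper}

Section~\ref{sec:prelim} collects the notation and the known results that we need. In Section~\ref{sec:details}, we restate the theorem in terms of oscillation and reduce it to two implications. The necessity of the weak-$A_\infty$ condition is proved in Section~\ref{sec:nec}. Its sufficiency takes two steps: we first construct a \emph{subharmonic} function with the desired oscillation (Section~\ref{sec:sub}), and then a \emph{holomorphic} one (Section~\ref{sec:hol}). Section~\ref{sec:example} contains the example.

\section{Preliminaries}\label{sec:prelim}

We normalise $\diam E=1$, write $d(z):=\dist(z,E)$, and let $\hat z$ be a point of $E$ nearest to $z$. Discs are closed unless stated otherwise, and $r_B$ is the radius of $B$.

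\subsection{Dyadic cubes}

Let $\cD$ be a system of dyadic cubes on $E$ \cite{Christ,DS}, whose first generation is $\{E\}$. A cube $Q$ of generation $k$ has $\diam Q\le\ell(Q):=2^{-k}$, has a centre $x_Q$ with $E\cap B(x_Q,c\ell(Q))\subset Q$, and has a small boundary:
\begin{equation}\label{eq:small}
 \sigma(\{x\in Q:\dist(x,E\setminus Q)\le t\ell(Q)\})\le Ct^{c}\sigma(Q),\qquad t>0.
\end{equation}
Cubes of different generations are regarded as different. We put $B_Q:=B(x_Q,\ell(Q))$. A cube $Q'$ is \emph{$M$-close} to $Q$ if $M^{-1}\le\ell(Q')/\ell(Q)\le M$ and $|x_{Q'}-x_Q|\le M\ell(Q)$.

A family $\cF\subset\cD$ is \emph{Carleson} if $\sum_{Q\in\cF,\,Q\subset Q_0}\sigma(Q)\le C\sigma(Q_0)$ for all $Q_0\in\cD$. The property survives finite unions, and also the addition of all cubes $M$-close to a member. If $\cF$ is Carleson, then every cube has a descendant outside $\cF$ within a bounded number of generations.

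A bounded sequence $(a_j)$ in $\C\setminus E$ is \emph{Carleson} if $\sum_{a_j\in B(x,r)}d(a_j)\le Cr$ for all $x\in E$ and $r>0$. Equivalently, cubes $Q_j\ni\hat a_j$ with $\ell(Q_j)\approx d(a_j)$ form a Carleson family, each being repeated boundedly often.

A \emph{tree} is a family of cubes with a largest member, its \emph{top}, that contains every cube lying between a member and the top. The following fact is standard; cf.\ \cite{DS}.

\begin{lemma}\label{lem:boundary}
Let $\cD$ be partitioned into trees whose tops form a Carleson family. For each $M$, the cubes that have an $M$-close cube in a different tree form a Carleson family.
\end{lemma}

\begin{proof}
After discarding the cubes to which some top is $CM$-close, we may replace the smaller cube of a pair by an ancestor and assume that the two have equal size. By symmetry, it then suffices to count the cubes $Q$ that have an equally large cube $Q'$, within distance $CM\ell(Q)$, in a different tree whose top is at least as large as the top $P$ of the tree of $Q$. Here $Q'\cap P=\emptyset$, since otherwise $P$ would lie between $Q'$ and its top.

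Given $Q_0\supset Q$, let $P^*$ be the smaller of $P$ and $Q_0$. Then $Q\subset P^*$ lies within $CM\ell(Q)$ of $E\setminus P^*$. By \eqref{eq:small}, the cubes with a given $P^*$ have total measure at most $C_M\sigma(P^*)$. Sum over $P^*=Q_0$ and over the tops contained in $Q_0$.
\end{proof}

\subsection{Uniform rectifiability}

The set $E$ is \emph{uniformly rectifiable} if it lies on a regular curve, that is, on the image of a $1$-Lipschitz map $\psi$ of a compact interval with $|\psi^{-1}(B)|\le Cr_B$ for all discs $B$. Equivalently, $E$ is contained in a connected regular set \cite{DS}. We use the following results, where $\gamma$ denotes analytic capacity.

\begin{theorem}\label{thm:known}
Let $E$ be regular.
\begin{enumerate}[\upshape(a)]
\item {\upshape(\cite{Christ,David,MMV})} Uniform rectifiability is equivalent to the $L^2(\sigma)$ boundedness of the Cauchy integral, and also to $\gamma(E\cap B(x,r))\ge cr$ for all $x\in E$ and $r\le1$.
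\item {\upshape(\cite{HMM}; for the plane, see \cite[Theorem 1.1]{GMT})} If $E$ is uniformly rectifiable, $u$ is bounded and harmonic on $\C\setminus E$, and $\varepsilon>0$, then there is $\varphi\in W^{1,1}_{\rm loc}(\C\setminus E)$ with $|u-\varphi|\le\varepsilon$ and $\int_{B(x,r)}|\nabla\varphi|\le Cr$ for all $x\in E$ and $r>0$.
\item {\upshape(The bilateral form \cite[Section 2]{HMM} of the corona decomposition of \cite{DS})} If $E$ is uniformly rectifiable and $\eta=10^{-3}$, then $\cD$ can be partitioned into trees with a Carleson family $\cT$ of tops, as follows. Each tree $S$ with more than one cube has a (rotated) Lipschitz graph $\Gamma_S$ of slope at most $\eta$ such that, for every $Q\in S$,
\begin{equation}\label{eq:corona}
 \sup_{x\in E\cap100B_Q}\dist(x,\Gamma_S)+\sup_{y\in\Gamma_S\cap100B_Q}d(y)\le\eta\ell(Q).
\end{equation}
\item {\upshape(\cite[Theorem 1.1]{MT})} There is a small absolute constant $\kappa_0>0$ with the following property. Let $\varepsilon,\varepsilon'\in(0,1)$, and suppose that each disc $B$ centred on $E$, of diameter at most $1$, has a point $z\in\kappa_0B\cap\Omega$ such that $Z\subset B$ and $\sigma(Z)\le\varepsilon\sigma(B)$ imply $\omega^z(Z)\le\varepsilon'\omega^z(B)$. Then the Cauchy integral is bounded on $L^2(\sigma)$.
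\end{enumerate}
\end{theorem}

\subsection{Harmonic measure}

By the \emph{path from $z$} we mean a Brownian motion $\beta_t$ started at $z$ and stopped at the time $\zeta$ when it hits $E$. Let $H_z(A)$ be the probability that it visits $A$. Let $G$ be the Green function of $\Omega$, with singularity $\log(1/|z-a|)$, extended by zero when the two points are not in the same component.

Since $E$ is regular, it has capacity comparable to $r$ in each $B(x,r)$ with $x\in E$ and $r\le1$. This has the following standard consequences \cite{GM}. For discs $B$ centred on $E$,
\begin{equation}\label{eq:hit}
 H_z(B)\le C\omega^z(\tfrac43B).
\end{equation}
For $x\in E$ and $s<r\le1$, and for either direction of crossing,
\begin{equation}\label{eq:cross}
 \mathbb P\big(\text{the path crosses }\{s<|w-x|<r\}\big)\le C(s/r)^\alpha .
\end{equation}
Here $C$ and $\alpha>0$ depend only on $C_0$. Finally, for $a$ in a bounded set,
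\begin{equation}\label{eq:green}
 G(z,a)\le CH_z(B(a,\tfrac12d(a)))\qquad\text{if }|z-a|\ge\tfrac12d(a).
\end{equation}

For a Borel set $Z\subset E$, put
\[
 \Theta_Z(z):=\sup\{\sigma(Z\cap B)/r_B: B\text{ is an open disc containing }z\}.
\]

\begin{lemma}\label{lem:H}
The weak-$A_\infty$ condition holds if and only if, for some $C,\theta>0$,
\begin{equation}\label{eq:H}
 \omega^z(Z)\le C\Theta_Z(z)^\theta\qquad\text{for all Borel }Z\subset E\text{ and }0<d(z)\le1.
\end{equation}
In this case, $E$ is uniformly rectifiable.
\end{lemma}

\begin{proof}
Assume \eqref{eq:weakA}. Cover $E$ by discs $B_i=B(x_i,|x_i-z|/20)$, $x_i\in E$, whose doubles have bounded overlap. Then $\sigma(Z\cap B_i)\le C\Theta_Z(z)r_{B_i}$, and summing \eqref{eq:weakA} over $i$ gives \eqref{eq:H}.

Conversely, let $Z\subset B=B(x,r)$ and $z\notin4B$. Stop the path when it reaches $\frac32B$, at a point $w$. Since $\Theta_Z(w)\le4\sigma(Z)/r$, we obtain \eqref{eq:weakA} from \eqref{eq:H} and \eqref{eq:hit}.

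For the last claim, take $z\in\kappa_0B$ with $d(z)\approx r_B$. Then $\omega^z(B)\ge c$ by \eqref{eq:hit}, and $\Theta_Z(z)\le C\sigma(Z)/r_B$. Hence parts (d) and (a) of Theorem~\ref{thm:known} apply.
\end{proof}

\begin{lemma}\label{lem:packing}
Assume \eqref{eq:H}. For a Carleson family $\cF$, a number $\lambda\ge1$, and a Carleson sequence $(a_j)$, we have
\[
 \sum_{\substack{Q\in\cF\\ \ell(Q)\le\lambda d(z)}}H_z(\lambda B_Q)\le C,\qquad
 \sum_{j:\,|z-a_j|\ge d(a_j)/2}G(z,a_j)\le C,
\]
uniformly for $0<d(z)\le1$.
\end{lemma}

\begin{proof}
Let $n:=\sum1_{2\lambda B_Q}$, summed over the cubes in the first sum. A disc $B\ni z$ that meets $E$ has $r_B\ge d(z)/2$. Let $\mathcal M$ be the maximal operator of $\sigma$. For $g\ge0$, the Carleson embedding lemma gives
\[
 \int_Bng\,d\sigma\le C\sum_{Q\in\cF,\,Q\subset CB}\sigma(Q)\inf_Q\mathcal Mg\le C\int_{CB}\mathcal Mg\,d\sigma.
\]
By duality, $\int_Bn^p\,d\sigma\le C_pr_B$ for all $p\in(1,\infty)$. Thus $\Theta_{\{n>t\}}(z)\le C_pt^{-p}$. Taking $p>1/\theta$ in \eqref{eq:H} yields $\int n\,d\omega^z\le C$, and the first bound follows from \eqref{eq:hit}.

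By \eqref{eq:green}, this also controls the terms of the second sum with $d(a_j)\le Cd(z)$. Consider those with $d(a_j)\approx2^kd(z)$, where $k$ is large. To reach $B(a_j,\frac12d(a_j))$, the path must first leave $B(\hat z,c2^kd(z))$, which has probability at most $C2^{-k\alpha}$. From any starting point, the expected number of these discs that it then visits is bounded, by \eqref{eq:hit} and the bounded overlap of their dilates. Sum over $k$.
\end{proof}

\section{The characterisation: detailed statement}\label{sec:details}

\begin{definition}
A function $f$ on $\Omega$ \emph{oscillates uniformly} if there is $\delta>0$ such that every disc $B(x,r)$, with $x\in E$ and $r\le1$, contains points $z,z'$ with
\[
 d(z),\,d(z')\ge\delta r,\qquad|f(z)-f(z')|\ge\delta.
\]
\end{definition}

\begin{theorem}\label{thm:details}
The conditions of Theorem~\ref{thm:main} are also equivalent to each of the following:
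\begin{enumerate}
\item[\upshape(iv)] Some bounded holomorphic function on $\Omega$ oscillates uniformly.
\item[\upshape(v)] The set $E$ is uniformly rectifiable, and some bounded harmonic map $u:\Omega\to\R^N$ oscillates uniformly.
\end{enumerate}
\end{theorem}

\begin{lemma}\label{lem:osc}
Let $b\in L^\infty(\sigma;\C^N)$ be such that $f=\cC b$ is bounded. Then $b$ is para-accretive if and only if $f$ oscillates uniformly. In this case, $E$ is uniformly rectifiable.
\end{lemma}

\begin{proof}
Let $b$ be para-accretive and $B=B(x,r)$. There is a cube $Q'\subset\frac12B$ with $|\int_{Q'}b\,d\sigma|\ge cr$. By \eqref{eq:small}, we may replace $1_{Q'}$ by a smooth $\phi$ supported in $B$, with $|\nabla\phi|\le C/r$, and retain this lower bound. Since $\bar\partial f=-\pi b\sigma$, for every constant $a$ we have
\[
 cr\le\Big|\int\phi b\,d\sigma\Big|=\frac1\pi\Big|\int(f-a)\bar\partial\phi\,dA\Big|\le\frac Cr\int_B|f-a|\,dA.
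\]
The set $B\cap\{d<tr\}$ has area at most $Ctr^2$. Fix a small $t$ and take $a=f(z)$, where $z\in B$ and $d(z)\ge tr$. Then the inequality provides $z'$.

Moreover, Vitushkin's localisation estimate \cite[Chapter 1]{Tolsa} gives $|\cC(\phi b)|\le C\|f\|_\infty$. Applied to a suitable coordinate of $b$, this shows that $\gamma(E\cap B)\ge cr$. So $E$ is uniformly rectifiable by Theorem~\ref{thm:known}(a).

Conversely, let $f$ oscillate uniformly. Given $Q$, choose $z,z'$ for the disc $B(x_Q,t\ell(Q))$, and write
\[
 f(z)-f(z')=\int kb\,d\sigma,\qquad k(w):=\frac{z-z'}{(w-z)(w-z')}.
\]
The integral over $E\setminus Q$ is $O(t\|b\|_\infty)$. Hence $|\int_Qkb\,d\sigma|\ge\delta/2$ for a fixed small $t$. On $E$, the function $k$ is bounded by $C/\ell(Q)$ and has Lipschitz constant at most $C/\ell(Q)^2$. Replacing it by a constant on each descendant of $Q$ of order $n$ changes the integral by at most $C2^{-n}$. For a fixed large $n$, one of these descendants $Q'$ must therefore satisfy $|\int_{Q'}b\,d\sigma|\ge c\sigma(Q)$.
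\end{proof}

Every bounded holomorphic $f$ on $\Omega$ has the form $f(\infty)+\cC b$ with $b\in L^\infty(\sigma)$ \cite[Chapter 6]{Tolsa}. Thus Lemma~\ref{lem:osc} gives
\[
 {\rm(iv)}\Rightarrow{\rm(i)}\Rightarrow{\rm(ii)}\Rightarrow{\rm(v)}.
\]
Theorems~\ref{thm:main} and \ref{thm:details} will follow once we prove (v)$\Rightarrow$(iii) and (iii)$\Rightarrow$(iv).

\section{Necessity of the weak-$A_\infty$ condition}\label{sec:nec}

Assume (v), with $|u|\le1$ and oscillation constant $\delta$, and put $\varepsilon:=\delta/20$. We first add to $E$ a region where $u$ has changed its value. This turns $E$ into an obstacle that has interior at every scale.

\begin{lemma}\label{lem:obstacle}
Let $0<\rho:=d(q)\le6$. There is a closed set $Y\supset E$ such that:
\begin{enumerate}[\upshape(a)]
\item $|u-u(q)|\ge\varepsilon$ on $Y\setminus E$;
\item if $y\in Y$ and $r\le\rho$, then $Y\cap B(y,r)$ contains a disc of radius $cr$;
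\item $\cH^1(\partial Y\cap B(q,2\rho))\le C\rho$.
\end{enumerate}
\end{lemma}

\begin{proof}
Decompose $\C\setminus E$ into closed Whitney squares $W$, fine enough that $u$ varies by at most $\varepsilon$ on each. Let $\varphi$ be an $\varepsilon$-approximation of $u$, obtained by applying Theorem~\ref{thm:known}(b) to its coordinates. Let $\varphi_W$ be its mean on $W$, so that $|\varphi_W-u|\le2\varepsilon$ on $W$. For $t\in[3\varepsilon,4\varepsilon]$, put
\[
 Y_t:=E\cup\bigcup\{W:|\varphi_W-u(q)|>t\}.
\]
These sets are closed and satisfy (a).

If $y\in E$, uniform oscillation provides $z\in B(y,r/2)$ with $d(z)\ge cr$ and $|u(z)-u(q)|\ge10\varepsilon$. The square containing $z$ lies in $Y_t$, which gives (b). If $y\in Y_t\setminus E$, we use the square of $y$ when $r\le2d(y)$, and the disc $B(\hat y,r/2)$ otherwise.

Finally, $\partial Y_t\setminus E$ consists of common sides of a selected square and an unselected one. Summing over adjacent squares near $q$ and using the Poincar\'e inequality,
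\[
\begin{split}
 \int_{3\varepsilon}^{4\varepsilon}\cH^1\big(B(q,2\rho)\cap\partial Y_t\setminus E\big)\,dt
 &\le C\sum_{W,W'}\diam(W)\,|\varphi_W-\varphi_{W'}|\\
 &\le C\int_{B(\hat q,C\rho)}|\nabla\varphi|\le C\rho.
\end{split}
\]
So (c) holds for some $t$.
\end{proof}

The next proof finds a Lipschitz domain by a projection argument, in the spirit of David--Jerison \cite{DJe}.

\begin{lemma}\label{lem:step}
There are $A>1$ and $c>0$ with the following property. If $0<d(q)\le6$ and $\Theta_Z(q)\le\lambda$, where $\lambda>0$, then with probability at least $c$ the path from $q$ hits $Y$ before it enters $U:=\{\Theta_Z>A\lambda\}$.
\end{lemma}

\begin{proof}
Rescale so that $d(q)=1$. By (a) and the gradient estimate for $u$, there is a disc $B_0=B(q,c_0)$, with $c_0\le\frac14$, such that $2B_0\cap Y=\emptyset$. By (b), there is a disc $B_1\subset Y\cap B(q,2)$ of radius at least $c$. We introduce a large number $\Lambda$ and then take $A$ large compared with $\Lambda$. The constants $c,c_1,c_2,\ldots$ will not depend on either.

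\emph{Step 1: the exceptional set.} Let $\mathcal B$ be the family of open discs $B$ that meet $B(q,2)$ and satisfy $\sigma(Z\cap B)>A\lambda r_B$. Each of them meets $E$. Since $\Theta_Z(q)\le\lambda$, each has radius at most $C/A$, and any disjoint subfamily has total radius at most $C/A$. By the Vitali covering lemma, every orthogonal projection of the open set $V:=\bigcup_{B\in\mathcal B}\Lambda B$ has length at most $C\Lambda/A$. Also $U\cap2B_0=\emptyset$.

\emph{Step 2: many free directions.} For $x\in\partial Y\cap B(q,2)$, let $I_x$ be the arc of unit vectors $e$ with $x+|x-q|e\in B_0$. Let $D_x\subset I_x$ be the Borel set of those $e$ for which the segment $(x,x+|x-q|e]$ misses $Y$.

Let $e$ be within a small fixed angle of the direction from the centre of $B_1$ to $q$. The lines parallel to $e$ that meet both $B_1$ and $\frac14B_0$ fill a strip of width at least $c$. At least half of them avoid $V$. On such a line, move from $\frac14B_0$ towards $B_1$ until the first point $x\in Y$. Then $x\in\partial Y\cap B(q,2)\setminus V$ and $e\in D_x$. As projections do not increase length, Fubini's theorem gives
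\[
 \int_{\partial Y\cap B(q,2)\setminus V}|D_x|\,d\cH^1(x)\ge c.
\]
By Lemma~\ref{lem:obstacle}(c), it follows that $|D_x|\ge c_1$ on a set $F_0\subset\partial Y\cap B(q,2)\setminus V$ with $\cH^1(F_0)\ge c_1$.

\emph{Step 3: a free sector.} Let $x\in F_0$ and $e\in I_x\setminus D_x$. Then $y=x+te\in Y$ for some $0<t\le|x-q|-c_0$. For every $s\le c_0/2$, the set $Y\cap B(y,st)$ contains a disc of radius $cst$. This disc blocks an arc of directions of length at least $cs$, lying within $2s$ of $e$.

Hence there is a fixed integer $n$ with the following property: if the middle third of an arc $J\subset I_x$ is not contained in $D_x$, then one of the $n$ equal parts of $J$ is disjoint from $D_x$. If this happened for all arcs in the first $k$ generations of the $n$-adic subdivision of $I_x$, we would have $|D_x|\le(1-1/n)^k|I_x|$. This is false for a fixed large $k$. So $D_x$ contains an arc of length at least $c_2$.

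The corresponding sector with vertex $x$ misses $Y\setminus\{x\}$, and it contains a disc of radius at least $c$ inside $\frac32B_0$. By pigeonholing, we find a single disc $\Delta$, with $r_\Delta\ge c_3$ and $2\Delta\subset\frac32B_0$, and a compact set $F\subset F_0$ with $\cH^1(F)\ge c_3$, such that
\begin{equation}\label{eq:cone}
 Y\cap\operatorname{int}\operatorname{conv}(\{x\}\cup2\Delta)=\emptyset,\qquad x\in F.
\end{equation}

\emph{Step 4: conclusion.} The domain $D:=\bigcup_{x\in F}\operatorname{int}\operatorname{conv}(\{x\}\cup\Delta)\subset B(q,2)$ is star-shaped with respect to every interior point of $\Delta$. It is therefore a Lipschitz domain with controlled constants. It misses $Y$, so $F\subset\partial D$.

By \eqref{eq:cone}, each $w\in\overline D$ satisfies $d(w)\ge c_4|w-x|$ for some $x\in F$. If $w$ belonged to a disc $B\in\mathcal B$, then $d(w)\le2r_B$, and hence $x\in\Lambda B$ for the choice $\Lambda:=2+2/c_4$. This contradicts $x\notin V$. Thus $\overline D\cap U=\emptyset$.

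With probability at least $c$, the path from $q$ reaches $\frac12\Delta$ without leaving $2B_0$. By Lavrentiev's theorem, harmonic measure in the chord-arc domain $D$ is an $A_\infty$ weight \cite[Chapter VII]{GM}. So the path then leaves $D$ through $F\subset Y$ with probability at least $c$.
\end{proof}

\begin{proof}[Proof of {\upshape(v)}$\Rightarrow${\upshape(iii)}]
We verify \eqref{eq:H} at a point $z$ with $0<d(z)\le1$. By outer regularity of $\sigma$, we may assume that $Z$ is non-empty and relatively open. Put $\lambda:=\Theta_Z(z)$, so that $\sigma(Z)\le3\lambda$. Since $\Theta_Z(w)\le2\sigma(Z)/d(w)$, the open sets
\[
 U_k:=\{\Theta_Z>A^k\lambda\},\qquad k\ge1,
\]
lie in $\{d\le6\}$. Let $\tau_k$ be the entrance time of $U_k$, with $\tau_0:=0$, and put $p_k:=\mathbb P(\tau_k<\zeta)$. Let $u_t$ be the bounded martingale $u(\beta_t)$, continued by its limit for $t\ge\zeta$.

On $\{\tau_k<\zeta\}$, Lemma~\ref{lem:step} applies at $q=\beta_{\tau_k}$, with $A^k\lambda$ in place of $\lambda$. So, with conditional probability at least $c$, either $\zeta\le\tau_{k+1}$, or $|u_t-u_{\tau_k}|\ge\varepsilon$ for some $t\in[\tau_k,\tau_{k+1}]$. By Doob's inequality,
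\[
 cp_k\le p_k-p_{k+1}+\varepsilon^{-2}\,\E|u_{\tau_{k+1}}-u_{\tau_k}|^2.
\]
The martingale increments are orthogonal, and those with $k\ge j$ vanish unless $\tau_j<\zeta$. Summing over $k\ge j$, we get
\[
 \sum_{k\ge j}p_k\le c^{-1}(1+4\varepsilon^{-2})\,p_j,\qquad j\ge0.
\]
Hence $p_k$ decays exponentially. If $A^k\lambda<C_0^{-1}$, then $U_k$ is a neighbourhood of $Z$, so that $\omega^z(Z)\le p_k$. The largest such $k$ gives \eqref{eq:H}; if there is none, the estimate is trivial.
\end{proof}

\section{Sufficiency: a subharmonic function}\label{sec:sub}

From now on we assume (iii). By Lemma~\ref{lem:H}, we have \eqref{eq:H} and $E$ is uniformly rectifiable.

\begin{proposition}\label{prop:sub}
There are a subharmonic function $v:\Omega\to[0,1]$, a number $\kappa>0$, a Carleson sequence $(c_j)$, and a Carleson family $\cF$ such that:
\begin{enumerate}[\upshape(a)]
\item $v$ is harmonic outside the discs $B(c_j,\frac14d(c_j))$;
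\item for every $Q\notin\cF$, there are $z,z'\in2B_Q$ with $\frac12\ell(Q)\le d(z),d(z')\le1$ and
\[
 v(z)\ge\kappa,\qquad v(z')=0.
\]
\end{enumerate}
\end{proposition}

The function $v$ will be the probability of avoiding a set that occupies one side of $E$ in each flat region. The difficulty is to choose the sides so that a path starting on a free side can always escape.

\subsection{Branches and their sides}

We use three large parameters, chosen in the order $\Lambda,M,m$, with $M\ge2000\Lambda$ and $m\ge4$. In the estimates below, $C$ does not depend on them.

Take the decomposition of Theorem~\ref{thm:known}(c). For $Q$ in a tree $S$ with a graph, let $W_Q^+$ and $W_Q^-$ be the parts of
\[
 \{w\in10B_Q:\dist(w,\Gamma_S)\ge\ell(Q)/10\}
\]
on the two sides of $\Gamma_S$. By \eqref{eq:corona}, we have $d\ge\ell(Q)/20$ on these sets. We can also choose interior points $z_Q^\pm\in W_Q^\pm\cap2B_Q$ with $d(z_Q^\pm)\ge\ell(Q)/2$.

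Call $Q\ne E$ \emph{clean} if all cubes $M$-close to it belong to its own tree. A \emph{root} is a clean cube whose parent is not clean. The root of a clean cube is the smallest root that contains it. By Lemma~\ref{lem:boundary}, the cubes that are not clean form a Carleson family, and so do the roots.

For a root $R$, let $\cP(R)$ consist of the clean cubes with root $R$ that lie exactly $m$ generations below $R$. For $P\in\cP(R)$, define the \emph{branch} of $P$ and its two \emph{sides} by
\[
 \cS(P):=\{Q\subset P: Q\text{ is clean with root }R\},\qquad
 K_P^\pm:=\bigcup_{Q\in\cS(P)}W_Q^\pm.
\]
Note that $K_P^\pm\subset11B_P\subset2B_R$, and that no root belongs to a branch. The discs $15B_P\subset 2B_R$, $P\in\cP(R)$, have bounded overlap, so \eqref{eq:hit} gives
\begin{equation}\label{eq:sumP}
 \sum_{P\in\cP(R)}H_w(11B_P)\le CH_w(4B_R),\qquad w\in\C\setminus E.
\end{equation}

Call $Q$ a \emph{test cube} if all cubes $300\Lambda$-close to it belong to one branch, and let $\cF$ consist of all other cubes. The branches and the remaining single cubes partition $\cD$ into trees with Carleson tops. Thus $\cF$ is Carleson by Lemma~\ref{lem:boundary}.

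For a family of signs $\xi=(\xi_P)$, one for each branch, put
\[
 K_\xi:=\bigcup_PK_P^{\xi_P},\qquad
 v_\xi(z):=\mathbb P(\text{the path from $z$ avoids $K_\xi$ at all positive times}).
\]
The set $K_\xi$ is closed in $\Omega$. The function $v_\xi$ is subharmonic, is harmonic outside $K_\xi$, and vanishes in the interior of $K_\xi$.

\begin{lemma}\label{lem:supp}
For every $\xi$, the function $v_\xi$ satisfies Proposition~\ref{prop:sub}{\upshape(a)}.
\end{lemma}

\begin{proof}
Let $Q\in\cS(P)$ be a test cube, $w\in W_Q^\pm$, and $t:=\dist(w,\Gamma_S)\in[\ell(Q)/10,11\ell(Q)]$. By \eqref{eq:corona}, there is $x\in E$ with $|x-w|\le t+\eta\ell(Q)$. The cube $Q'\ni x$ with $t/2<\ell(Q')\le t$ is $40$-close to $Q$, so it belongs to $\cS(P)$. Moreover, $w$ is an interior point of $W_{Q'}^\pm$.

Hence $\partial K_\xi\cap\Omega$ is covered by the sets $W_Q^\pm$ with $Q\in\cF$. Each of these is covered by boundedly many discs $B(a,\frac14d(a))$ centred in it, and all the centres together form a Carleson sequence.
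\end{proof}

\subsection{Random signs}

We first show that a path can change sides only by passing through a gap of $E$ and then travelling far from that gap.

\begin{lemma}\label{lem:gap}
Let $P\in\cP(R)$. Suppose that an arc in $2B_R\cap\Omega$, of diameter at most $\rho$, runs from one side of $P$ to the other. Then there is $T\in\cT$ with $M\ell(T)\le202\rho$ such that the arc visits $2B_T$ and afterwards leaves $\frac M{300}B_T$.
\end{lemma}

\begin{proof}
Let $S$ be the corona tree of $R$. The arc passes through a point $y\in\Gamma_S$ and later reaches a point $w\in W_Q^\pm$ with $Q\in\cS(P)$. Put $s:=|w-y|$, so that $\ell(Q)/10\le s\le\rho$.

Let $Q^*\supset Q$ be the smallest cube with $y\in2B_{Q^*}$. It is contained in $R$, so it is clean. If $Q^*\ne Q$, then minimality gives $\frac12\ell(Q^*)\le|y-x_Q|\le s+10\ell(Q)$. In either case, $\ell(Q^*)\le202s$.

By \eqref{eq:corona}, we have $d(y)\le\eta\ell(Q^*)$. Follow the cubes containing $\hat y$ downwards, starting from size $\ell(Q^*)$. Those of size at least $\ell(Q^*)/M$ belong to $S$, because $Q^*$ is clean. Whenever one of them, say $Q'$, belongs to $S$ and has $y\in2B_{Q'}$, we get $d(y)\le\eta\ell(Q')$. Then the next cube $Q''$ also has $y\in2B_{Q''}$.

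Since $d(y)>0$, we eventually reach a first cube $T\notin S$. It is the top of its tree, $y\in2B_T$, and $M\ell(T)\le202s$. Finally, $|w-x_T|\ge s-2\ell(T)>\frac M{300}\ell(T)$.
\end{proof}

\begin{lemma}\label{lem:random}
For suitable $\Lambda$ and $M$, there are $\kappa>0$ and $L<\infty$ such that the following holds for all large $m$. Let $Q\in\cS(P_0)$ be a test cube. Fix arbitrary signs for the branches whose roots have size at least $\ell(Q)$, and choose all other signs independently and uniformly. Then $z:=z_Q^{-\xi_{P_0}}$ satisfies
\begin{equation}\label{eq:random}
 \E\,v_\xi(z)\ge2\kappa,\qquad\sum_{R:\,\ell(R)<\ell(Q)}H_z(4B_R)\le L.
\end{equation}
Moreover, $z\notin4B_R$ for every root $R$ with $\ell(R)<\ell(Q)$.
\end{lemma}

\begin{proof}
Write $\ell:=\ell(Q)$, and call a root $R$, and its branches, \emph{small} if $\ell(R)<\ell$. The second bound in \eqref{eq:random} follows from Lemma~\ref{lem:packing}, with $L$ depending on $M$ but not on $m$. A small root with $z\in4B_R$ would be $8$-close to $Q$. It would then belong to a branch, which is impossible.

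Let $R_0$ be the root of $P_0$. As $Q$ is a test cube, $150\Lambda\ell\le\ell(P_0)\le1$, and hence $\Lambda B_Q\subset2B_{R_0}$.

We claim that, apart from small branches, only $\cS(P_0)$ has a side meeting $\Lambda B_Q$. Indeed, if $W_{Q'}^\pm$ meets $\Lambda B_Q$, then $\ell(Q')\le20\Lambda\ell$ and $|x_{Q'}-x_Q|\le201\Lambda\ell$. If $\ell(Q')\ge\ell$, then $Q'\in\cS(P_0)$ by the definition of a test cube. Otherwise, the ancestor of $Q'$ of size $\ell$ belongs to $\cS(P_0)$. If the root of $Q'$ is not small, then it is also the root of this ancestor, and again $Q'\in\cS(P_0)$.

Consider three events for the path from $z$:
\begin{enumerate}
\item It leaves $\Lambda B_Q$.
\item For some $T\in\cT$ with $M\ell(T)\le404\Lambda\ell$, it visits $2B_T$ and afterwards leaves $\frac M{300}B_T$.
\item For some small root $R$ and some $P\in\cP(R)$, it visits $11B_P$ and afterwards leaves $2B_R$.
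\end{enumerate}
By \eqref{eq:cross}, Lemma~\ref{lem:packing} for the family $\cT$, and \eqref{eq:sumP}, their probabilities are at most
\[
 C\Lambda^{-\alpha},\qquad CM^{-\alpha},\qquad CL2^{-m\alpha},
\]
respectively. Choosing $\Lambda$, $M$ and $m$ in this order, we make each at most $\frac16$.

If none of the events occurs, Lemma~\ref{lem:gap} shows that the path visits at most one side of each branch. In particular, it avoids $K_{P_0}^{\xi_{P_0}}$, because it starts on the opposite side. Let $\nu$ be the number of small branches of which it visits a side. Given such a path, the random signs let it avoid $K_\xi$ with probability exactly $2^{-\nu}$.

By \eqref{eq:sumP}, the expectation of $\nu$ is at most $CL$. So, with probability at least $\frac14$, none of the three events occurs and $\nu\le4CL$. This proves the first bound in \eqref{eq:random}, with $2\kappa:=2^{-4CL-2}$.
\end{proof}

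\subsection{Deterministic signs}

A random choice will in general fail at some test cubes. To succeed at all of them, we use the method of conditional expectations. The reason for splitting each root into many branches is that their joint effect is then almost deterministic.

List the roots as $R_1,R_2,\ldots$ in order of non-increasing size. Once the signs have been chosen for $R_1,\ldots,R_j$, let $v_j$ be the expectation of $v_\xi$ over the remaining signs.

\begin{lemma}\label{lem:derandom}
The signs can be chosen successively so that
\[
 |v_j(z)-v_{j-1}(z)|\le C2^{-m\alpha/2}H_z(4B_{R_j}),\qquad z\in\C\setminus(E\cup4B_{R_j}).
\]
\end{lemma}

\begin{proof}
Write $R:=R_j$, and let $\E_R$ denote expectation over the signs in $\cP(R)$. Freeze all other signs, and let $K'$ be the part of $K_\xi$ that they determine. Put $g:=v_\xi-\E_Rv_\xi$, extended by zero on $E$.

For $w\notin3B_R$, changing $\xi_P$ changes $v_\xi(w)$ by at most $H_w(11B_P)$, and this is at most $C2^{-m\alpha}$ by \eqref{eq:cross}. The Efron--Stein inequality \cite{ES} and \eqref{eq:sumP} give
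\[
 \E_R|g(w)|^2\le C\sum_{P\in\cP(R)}H_w(11B_P)^2\le C2^{-m\alpha}.
\]
Thus $J:=\ell(R)^{-2}\int_{5B_R\setminus3B_R}|g|\,dA$ satisfies $\E_RJ\le C2^{-m\alpha/2}$.

The signs in $\cP(R)$ play no role until the path reaches $2B_R$. If $\tau$ is a stopping time that precedes this moment, the strong Markov property gives
\[
 g(w)=\E\big[g(\beta_\tau);\ \tau<\zeta,\ \text{the path from $w$ avoids $K'$ during }(0,\tau]\big].
\]
Apply this first with the exit times of the discs of radius less than $\ell(R)$ centred at $w\in\partial(4B_R)$. Averaging over the radius, we get $|g(w)|\le CJ$. Apply it next with the hitting time of $4B_R$. This yields $|g(z)|\le CJH_z(4B_R)$ for $z\notin4B_R$.

Finally, $v_j-v_{j-1}$ is the expectation of $g$ over the signs of the later roots. By Fubini's theorem, we can choose the signs in $\cP(R)$ so that the corresponding expectation of $J$ is at most $C2^{-m\alpha/2}$.
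\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:sub}]
Let $v:=v_\xi$, with the signs from Lemma~\ref{lem:derandom}. Part (a) is Lemma~\ref{lem:supp}. For a test cube $Q\in\cS(P_0)$, put $z':=z_Q^{\xi_{P_0}}$ and $z:=z_Q^{-\xi_{P_0}}$. Then $v(z')=0$.

Let $n$ be the number of roots of size at least $\ell(Q)$. By Lemma~\ref{lem:random}, we have $v_n(z)\ge2\kappa$. For $j\ge n$, we also have $|v(z)-v_j(z)|\le\sum_{i>j}H_z(4B_{R_i})$, which tends to zero. Summing the estimates of Lemma~\ref{lem:derandom} over $j>n$, we conclude that
\[
 v(z)\ge2\kappa-CL2^{-m\alpha/2}\ge\kappa
\]
for large $m$, since $\kappa$ and $L$ do not depend on $m$.
\end{proof}

\section{Sufficiency: a holomorphic function}\label{sec:hol}

We want a large multiple of $v$ to be approximately $\log|f|$. For this, its Riesz measure must be replaced by integer point masses, and its periods must be removed. We begin with the periods. Removing them by placing one zero in each gap is a classical device, which goes back to Jacobi inversion; see Widom \cite{Widom}, and Jones--Marshall \cite{JM} for related uniform estimates. Here the gaps come from a regular curve through $E$.

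\begin{lemma}\label{lem:periods}
Let $u$ be harmonic on $\Omega$, except at a discrete set of finite points $a$, near which $u-n_a\log|z-a|$ is harmonic for some positive integer $n_a$. Then there is a Carleson sequence $(a_j)$, whose bound and Carleson constant depend only on $E$, such that
\[
 u-\sum_jG(\cdot,a_j)=\log|f|
\]
for a holomorphic function $f$ on $\Omega$.
\end{lemma}

\begin{proof}
Let $\psi$ be a regular curve through $E$ with endpoints in $E$, and let $I_j$ be the closures of the components of $\psi^{-1}(\Omega)$. For $t=(t_j)\in\prod_jI_j$, put $a_j:=\psi(t_j)$. Points $a_j\in E$ are to be omitted; for them $G(\cdot,a_j)=0$ and $\omega^{a_j}=\delta_{a_j}$.

The interval of radius $d(a_j)$ about $t_j$ lies in $I_j$. If $a_j\in B(x,r)$ with $x\in E$, then $\psi$ maps this interval into $B(x,2r)$. Hence $(a_j)$ is Carleson, uniformly in $t$.

Given a compact subset of $\Omega$, all but finitely many of the arcs $\psi(I_j)$ stay away from it. Apply Lemma~\ref{lem:packing} with $a_j$ maximising $G(z,\cdot)$ on $\psi(I_j)$, and then use Harnack's inequality. It follows that the tails of $\sum_jG(\cdot,a_j)$ tend to zero locally uniformly in $\Omega$, and uniformly in $t$.

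For a relatively open and closed set $F\subset E$, choose a cycle in $\C\setminus E$ that avoids the singularities and winds once around $F$ and not around $E\setminus F$. Let $\Phi_u(F)\in\R/\Z$ be the outward flux of $u$ through this cycle, divided by $2\pi$. It does not depend on the cycle, it is finitely additive in $F$, and $\Phi_u(E)=0$. By Green's formula, the corresponding quantity for $G(\cdot,a)$ is $\omega^a(F)$ modulo $1$.

Every cycle in $\C\setminus E$ is homologous to an integer combination of such cycles. So $f$ exists as soon as
\begin{equation}\label{eq:flux}
 \sum_j\omega^{a_j}(F)=\Phi_u(F)\quad\text{in }\R/\Z
\end{equation}
for all $F$. Each term is continuous in $t_j$, because all points of $E$ are regular for the Dirichlet problem. The series converges in $\R/\Z$ uniformly in $t$, by the previous paragraph. Thus each equation \eqref{eq:flux} defines a closed subset of the compact space $\prod_jI_j$. It therefore suffices to solve \eqref{eq:flux} for the members of one finite open and closed partition $F_1,\ldots,F_n$ of $E$.

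Join two indices by an edge $j$ if $\psi(I_j)$ has its endpoints in the corresponding sets. Since $\psi$ is a curve, the resulting graph is connected. Choose a spanning tree, and put $t_j$ at an endpoint for all edges outside it.

An edge from $F_i$ to $F_k$ gives a loop $t_j\mapsto(\omega^{a_j}(F_1),\ldots,\omega^{a_j}(F_n))$ in the torus
\[
 \mathbb T:=\{x\in(\R/\Z)^n:x_1+\dots+x_n=0\},
\]
with homology class $e_k-e_i$. The $n-1$ classes from the spanning tree form a basis of $H_1(\mathbb T)=\{x\in\Z^n:\sum x_i=0\}$. The sum of these loops is then a map between tori of degree $\pm1$, so it is onto. In particular, it takes the value $(\Phi_u(F_i))_{i=1}^n$.
\end{proof}

\begin{proof}[Proof of {\upshape(iii)}$\Rightarrow${\upshape(iv)}]
Take $v$ from Proposition~\ref{prop:sub}. Its Riesz decomposition is
\[
 v=h-\sum_j\int G(\cdot,a)\,d\mu_j(a),
\]
where $0\le h\le1$ is harmonic and $\mu_j\ge0$ is carried by $\Delta_j:=B(c_j,\frac14d(c_j))$. The potential is at most $1$, and $G(c_j,\cdot)\ge\log4$ on $\Delta_j$. Hence $\|\mu_j\|\le1$.

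Let $k$ be a large integer. Split each $\Delta_j$ into at most $Ck^2$ cells of diameter at most $d(c_j)/k$. In each cell $e$, place a point with multiplicity $\lfloor k^3\mu_j(e)\rfloor$. Let $\nu_j$ be the resulting measure, and put
\[
 u:=k^3h-\sum_j\int G(\cdot,a)\,d\nu_j(a).
\]
The series converges away from these points, by Lemma~\ref{lem:packing} and Harnack's inequality.

If $z\notin2\Delta_j$, then $G(z,\cdot)$ is non-negative and harmonic in $2\Delta_j$. So it is at most $CG(z,c_j)$ on $\Delta_j$, and it varies by at most $Ck^{-1}G(z,c_j)$ on each cell. Therefore
\[
 \Big|\int G(z,a)\,d(k^3\mu_j-\nu_j)(a)\Big|\le Ck^2G(z,c_j).
\]

Apply Lemma~\ref{lem:periods} to $u$. The resulting function $f$ is bounded, since $\log|f|\le k^3$. By Lemma~\ref{lem:packing},
\begin{equation}\label{eq:approx}
 \big|\log|f(z)|-k^3v(z)\big|\le Ck^2,
\end{equation}
with $C$ independent of $k$, whenever $0<d(z)\le1$ and $z$ lies outside all the discs $2\Delta_j$ and $B(a_j,\frac12d(a_j))$.

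Add to $\cF$ the cubes $Q$ for which one of the points $z,z'$ of Proposition~\ref{prop:sub}(b) lies in one of these discs. Each disc accounts for boundedly many cubes, whose size and distance from it are controlled by its radius. So the enlarged family is still Carleson. For every cube outside it, \eqref{eq:approx} gives
\[
 |f(z)|-|f(z')|\ge e^{\kappa k^3-Ck^2}-e^{Ck^2}\ge1,
\]
once $k$ is fixed large enough.

Given $x\in E$ and $r\le1$, take the cube containing $x$ with size in $(r/8,r/4]$. Within a bounded number of generations, it has a descendant outside the enlarged family. The two points of that descendant show that $f$ oscillates uniformly.
\end{proof}

This completes the proofs of Theorems~\ref{thm:main} and \ref{thm:details}.

\section{The counterexample}\label{sec:example}

It remains to supply the set used in Corollary~\ref{cor:example}. The phenomenon is that of Bishop--Jones \cite{BJ}: most of the length is screened from the path by much smaller pieces.

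\begin{proposition}\label{prop:example}
There are a compact, regular, uniformly rectifiable set $E$ and a set $Z\subset E$ with $\sigma(Z)=0$ and $\omega^z(Z)\ge\frac12$ for some $z\in\Omega$.
\end{proposition}

\begin{proof}
Let $N_n\ge100$ be integers, and put $r_0:=1$ and $r_{n+1}:=r_n/(100N_n)$. Start from the unit circle. A circle $\Sigma$ of generation $n$ has radius $r_n$. Its \emph{ring} is the concentric circle of radius $2r_n$, and $D_\Sigma$ is the concentric disc of radius $3r_n$. Its children are $N_n$ circles of radius $r_{n+1}$, centred at equally spaced points of the ring.

Consecutive centres are between $800r_{n+1}$ and $1300r_{n+1}$ apart. Thus the discs $100D_\Sigma$ of one generation are disjoint, and each lies in the disc $D_{\Sigma^*}$ of its parent $\Sigma^*$. Let $E$ be the union of all the circles and the limit set $Z:=\bigcap_n\bigcup_{\Sigma\text{ of generation }n}D_\Sigma$. The radii in generation $n$ add up to $100^{-n}$, so $\cH^1(Z)=0$.

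\emph{Lower regularity.} Let $x\in E$ and $10r_{n+1}<s\le10r_n$. Either $x$ lies on a circle of radius at least $s/10$, or it lies in a disc $D_\Sigma$ of generation $n+1$. In the second case, $B(x,s)$ contains at least $cs/r_{n+1}$ circles of that generation. In both cases, $\sigma(B(x,s))\ge cs$.

\emph{A connected regular superset.} Let the \emph{piece} of $\Sigma$ be the union of $\Sigma$, $\partial D_\Sigma$, the arcs of the ring outside the children's discs, and a radial segment from $\Sigma$ to $\partial D_\Sigma$ passing midway between two children. The union $\Gamma$ of $Z$ and all the pieces is compact and connected, and it contains $E$. The pieces of a circle of generation $n$ and of all its descendants have total length at most $Cr_n$.

Let $B$ be a disc of radius $s\in[r_{n+1},r_n)$. It meets at most $Cs/r_{n+1}$ discs $D_\Sigma$ of generation $n+1$, so the generations after $n$ contribute length at most $Cs$ to $\Gamma\cap B$. It meets at most one piece of each generation $k\le n$, in length at most $Cs$. If it meets a piece of generation $k+2\le n$, then it lies in the interior of a disc $D_\Sigma$ of generation $k+1$, and so it misses all pieces of generations up to $k$. Hence at most two of these generations contribute, and $\cH^1(\Gamma\cap B)\le Cs$.

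Thus $E$ is regular and uniformly rectifiable, with constants independent of the numbers $N_n$.

\emph{Harmonic measure.} Start the path at $z=4$. To hit a circle $\Sigma$ of generation $n$, it must first reach the ring of $\Sigma$, where it is within $Cr_n/N_n$ of $E$, and then travel a distance at least $r_n$. By \eqref{eq:cross} and \eqref{eq:hit},
\[
 \omega^z(\Sigma)\le CN_n^{-\alpha}H_z(D_\Sigma)\le CN_n^{-\alpha}\omega^z(3D_\Sigma).
\]
The discs $3D_\Sigma$ of one generation are disjoint. Therefore $\omega^z(E\setminus Z)\le C\sum_nN_n^{-\alpha}$, which is at most $\frac12$ if the $N_n$ are large enough.
\end{proof}

\end{document}
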